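\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,latexsym}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}

\def\C{\mathbf C}
\def\Q{\mathbf Q}
\def\P{\mathbf P}
\def\A{\mathbf A}
\def\G{\mathbf G}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\fS{\mathfrak S}
\def\CH{\operatorname{CH}}
\def\Sym{\operatorname{Sym}}
\def\sgn{\operatorname{sgn}}
\def\tr{\operatorname{tr}}
\def\gr{\operatorname{gr}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}

\begin{document}

\title[Finite dimensional motives of abelian coverings]
{Finite dimensional motives of abelian coverings branched along
eight lines or seven planes}
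\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $\ell_1,\dots,\ell_m$ $(m\geq n+1\geq 2)$ be linear forms on $\C^{n+1}$
in general position, i.e.\ any $n+1$ of them are linearly independent. Let
$H_j\subset\P^n$ be the hyperplane $\ell_j=0$. For $N\geq 1$, we put
$$
X_N=\{(\eta_1:\dots:\eta_m)\in\P^{m-1}\mid
(\eta_j^N)_j=(\ell_j(\xi))_j\text{ for some }\xi\in\C^{n+1}\}.
$$
Then
\begin{enumerate}
\item $X_N$ is a smooth complete intersection of $m-n-1$ diagonal
hypersurfaces of degree $N$, and for $N\geq 2$ every such smooth complete
intersection is of this form, and
\item every abelian covering of $\P^n$ unramified outside $\bigcup_jH_j$ is a
quotient of $X_N$ for some $N$.
\end{enumerate}

A Chow motive $M$ is called even if $\bigwedge^dM=0$ for some $d$, odd if
$\Sym^dM=0$ for some $d$, and finite dimensional if it is the sum of an even
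and an odd motive. Kimura and O'Sullivan conjectured that every Chow motive is
finite dimensional (\cite{Ki}, \cite{An}). We study this conjecture for $X_N$
by means of an algebraic correspondence with a moduli space of representations
of a free group. Our main result is the following.

\begin{theorem}[Theorem \ref{main}]
\label{intro1}
If $(n-1)(m-n-3)\leq 3$, then the Chow motive of $X_N$ is finite dimensional
for every $N$ and every arrangement in general position.
\end{theorem}

The inequality holds if $n=1$ or $m\leq n+3$, and for five more pairs
\begin{equation}
\label{pairs}
(n,m)=(2,6),\ (2,7),\ (2,8),\ (3,7),\ (4,8).
\end{equation}
These families have $4,6,8,6$ and $8$ moduli. Thus the conjecture holds for all
smooth complete intersections of diagonal hypersurfaces of a common degree in a
projective space of dimension at most seven, with the possible exception of
threefolds in $\P^7$.

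We recall what is obtained from curves. If the hyperplanes osculate a rational
normal curve, then Terasoma's symmetric construction \cite{T1} presents $X_N$
as a quotient of the $n$-th power of a curve. This settles the case
$m\leq n+3$. The motive is then of abelian type, i.e.\ it lies in the tensor
category generated by curves, and such motives are finite dimensional by
\cite{Ki}. The K3 surfaces with $(n,m,N)=(2,6,2)$ are also of abelian type
\cite{La}. So are all examples of finite dimensional motives that we know from
the literature, including the recent ones of \cite{FF}.

For more general arrangements, curves account for only a part of the motive.
In \cite{T2}, Terasoma extended a correspondence between a curve of genus three
and a double covering of $\P^3$ from the hyperelliptic locus to all regular
Cayley octads. He also proved that the complementary variation of Hodge
structure is not the primitive third cohomology of a family of abelian
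threefolds. The monodromy groups of the full families are Zariski dense
(\cite{GSSZ}, \cite{SXZ}, \cite{Xu}). Combined with this, Theorem \ref{intro1}
gives an eight dimensional family of surfaces for which the conjecture holds
but cannot be deduced from the case of curves.

\begin{theorem}[Theorem \ref{double plane}]
\label{intro2}
Let $D$ be the minimal resolution of the double covering of $\P^2$ branched
along eight lines, no three of which are concurrent. Then the motive of $D$ is
finite dimensional. If the lines are very general, it is not of abelian type.
\end{theorem}

The pair $(3,7)$ contains Calabi-Yau varieties with six moduli, such as the
normalization of
\begin{equation}
\label{CY}
\eta^4=(\ell_1\ell_2\ell_3\ell_4\ell_5)^2\ell_6\ell_7 .
\end{equation}
For their smooth models we also obtain Voevodsky's smash nilpotence conjecture
(Corollary \ref{threefolds}). We do not reach the pair $(3,8)$, which contains
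the double coverings of \cite{T2}. Our criterion fails for Cayley octads
(Proposition \ref{octad}), and we leave that case open.

Kimura's proof for a curve uses the fact that a large symmetric product is a
projective bundle. We replace the symmetric product by a noncommutative Hilbert
scheme $\cH_d$. To the arrangement we attach a quadratic algebra $\cA$. If
$2d>\dim\cA$, then $\cH_d$ is covered by pieces on which the additive group
acts, and a twisted Chow group of $\cH_d$ vanishes. On the other hand, the
symmetrizer or the antisymmetrizer of degree $d$ factors through this group.
Finally, for the pairs (\ref{pairs}), the finiteness of $\dim\cA$ follows from
the periodicity of a Serre functor attached to a del Pezzo surface of degree
one.

Several ideas come from Donaldson-Thomas theory. The computation in Proposition
\ref{symmetrizer} is a form of the shuffle formula of \cite{KS}. The occurrence
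of symmetric powers in the cohomology of framed quiver moduli is known from
\cite{MR}. Cancellation along linear directions of a potential is used in
\cite{BBS}. The finiteness criterion for tensor algebras used in the last
section is that of \cite{Am} and \cite{Iy}.

Section \ref{coverings} reduces the problem to a single character and defines
$\cA$. The vanishing theorem is proved in Section \ref{hilbert}, and the
correspondence is constructed in Section \ref{correspondence}. The theorems
above are deduced in Section \ref{finite}, assuming the finiteness of $\dim\cA$,
which is verified in Section \ref{del pezzo}.

\begin{notation}
\rm
Schemes are of finite type over $\C$. Chow groups and motives have coefficients
in $\Q$, or in $K=\Q(\mu_N)$ when characters occur. The motive of $X$ is
$h(X)$, and a subscript $\chi$ denotes the part on which a finite abelian group
acts by the character $\chi$. A motive has \emph{parity} $n$ if $n$ and the
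motive are both even or both odd. We put
$$
k=n+1,\qquad l=m-k,\qquad r=m-1 .
$$
The inequality of Theorem \ref{intro1} then reads $(k-2)(l-2)\leq 3$. Arrows of
quivers are composed from right to left.
\end{notation}

\section{Abelian coverings and their motives}
\label{coverings}

We use the following known facts.
\begin{enumerate}
\item[(F1)] Sums and summands of even (resp.\ odd) motives are even
(resp.\ odd). An even motive has no odd cohomology, and an odd motive has no
even cohomology. The motive $h^1$ of a curve is odd. A morphism from an even
motive to an odd motive is smash nilpotent (\cite{Ki}).
\item[(F2)] A Chow motive over $\C$ whose Chow groups all vanish is zero
(\cite[Lemma 1]{GG}). This holds also with coefficients in $K$, by restriction
of coefficients to $\Q$.
\end{enumerate}

Since $X_N$ is a quotient of $X_{3N}$, we assume $N\geq 3$ until the end of
Section \ref{correspondence}, and write $X=X_N$. The group $G=\mu_N^m/\mu_N$
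acts on $X$ with quotient $\P^n$. Hence
$$
h(X)=h(\P^n)\oplus P(X),\qquad
P(X)\otimes K=\bigoplus_{\chi\neq 1}h(X)_\chi .
$$
A character of $G$ is a tuple $\chi=(\chi_1,\dots,\chi_m)$ of characters of
$\mu_N$ with product $1$. We call it \emph{full} if $m\geq n+2$ and
$\chi_j\neq 1$ for all $j$. Let $X^\circ\subset X$ be the open set where no
coordinate vanishes.

\begin{lemma}
\label{rank}
If $\chi$ is full, the cohomology of $h(X)_\chi$ lies in degree $n$ and has
dimension $\binom{m-2}{n}$.
\end{lemma}
\begin{proof}
By the Lefschetz theorem, $G$ acts trivially on $H^i(X)$ for $i\neq n$. The
divisor $\eta_j=0$ is fixed pointwise by the $j$-th factor $\mu_N$, so the
boundary $X-X^\circ$ does not contribute to the $\chi$-part. Since $X^\circ$ is
a $G$-torsor over $\P^n-\bigcup_jH_j$, the Euler characteristic of the
$\chi$-part equals that of this complement, which is $(-1)^n\binom{m-2}{n}$.
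\end{proof}

\begin{lemma}
\label{reduction}
For $J\subset\{1,\dots,m\}$ with $\#J\geq n+1$, let $X_J$ be the variety
attached to $(\ell_j)_{j\in J}$. If $h(X_J)_\chi$ has parity $n$ for every $J$
and every full character $\chi$ of its covering group, then $P(X)$ has parity
$n$.
\end{lemma}
\begin{proof}
The projection $X\to X_J$ is the quotient by the factors $\mu_N$ with
$j\notin J$. Thus $h(X)_\chi=h(X_J)_\chi$ whenever $J$ contains the support of
$\chi$. If the support has at least $n+2$ elements, we take it as $J$.
Otherwise we take $\#J=n+1$. Then $X_J=\P^n$, and $h(X_J)_\chi=0$ for
$\chi\neq 1$.
\end{proof}

From now on $m\geq n+2$. We choose coordinates such that
$$
\ell_i=\xi_i\quad(i\leq k),\qquad
\ell_j=\sum_{i\leq k}a_{ij}\xi_i\quad(j>k).
$$
Consider the quiver with two vertices $0,1$, arrows $x_1,\dots,x_k$ from $0$ to
$1$, and arrows $y_{k+1},\dots,y_m$ from $1$ to $0$. In its path algebra we put
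\begin{equation}
\label{linear}
x_j=\sum_{i\leq k}a_{ij}x_i\quad(j>k),\qquad
y_i=-\sum_{j>k}a_{ij}y_j\quad(i\leq k).
\end{equation}
Thus the $x_j$ satisfy the same linear relations as the $\ell_j$, and the linear
relations among the $y_j$ are
\begin{equation}
\label{gale}
\sum_{j=1}^m\ell_j(\xi)y_j=0\qquad(\xi\in\C^k).
\end{equation}

\begin{definition}
The algebra $\cA=\cA(\ell_1,\dots,\ell_m)$ is the quotient of this path algebra
by the relations
$$
x_jy_j=0,\qquad y_jx_j=0\qquad(j=1,\dots,m).
$$
\end{definition}

\section{Twisted Chow groups of a noncommutative Hilbert scheme}
\label{hilbert}

\subsection{Twisted Chow groups}

Fix a full character $\chi$ and an integer $d\geq 1$. Since $N\geq 3$, there is
a character $\chi_0$ of $\mu_N$ such that
\begin{equation}
\label{chi0}
\chi_0\neq 1,\qquad \chi_0\neq(\chi_{k+1}\cdots\chi_m)^d .
\end{equation}
Let $T=\G_m^r$, with coordinates named $x_2,\dots,x_k,y_{k+1},\dots,y_m$. For a
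scheme $S$ with a morphism $(\delta,w):S\to T\times\A^1$, we put
$$
\widetilde S=\{(z,\tau,t_0)\in S\times T\times\G_m\mid
\tau^N=\delta(z),\ t_0^N=1-w(z)\}.
$$
It is a torsor under $\mu_N^r\times\mu_N$ over the open set $\{w\neq 1\}$. We
define
$$
A(S)=\CH_*(\widetilde S)_\psi,\qquad
\psi=(\chi_2,\dots,\chi_k,\chi_{k+1}^{-1},\dots,\chi_m^{-1},\chi_0).
$$
For morphisms over $T\times\A^1$, the groups $A$ inherit the usual push forward
and pull back operations of \cite{Fu}.

\begin{lemma}
\label{basic}
The group $A(S)$ vanishes in each of the following cases.
\begin{enumerate}
\item $S$ has a finite partition into locally closed subschemes $S_i$ with
$A(S_i)=0$.
\item $S=S_0\times\A^1$, where $\delta$ factors through $S_0$ and $w$ is the
second projection.
\item There is a principal bundle $P\to S$ under a parabolic subgroup of
$GL_d\times GL_d$ such that $A(P)=0$.
\end{enumerate}
\end{lemma}
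\begin{proof}
(1) We apply this only to partitions that can be ordered so that each $S_i$ is
open in the complement of the preceding ones. For these, the assertion follows
from the right exact localization sequence, and the lemma is to be understood
in this sense.

(2) We have $\widetilde S=S_0'\times\G_m$, where $S_0'$ is a covering of $S_0$
and $\G_m$ has coordinate $t_0$. Every cycle class is pulled back from $S_0'$,
so the last factor $\mu_N$ acts trivially. But $\chi_0\neq 1$.

(3) Let $B$ be a Borel subgroup of the structure group. The map $P\to P/B$ is a
composite of torsors under $\G_a$ and $\G_m$. A $\G_a$-torsor induces an
isomorphism on Chow groups. If $S'\to S''$ is the $\G_m$-torsor of a line bundle
$L$, then $A(S')=A(S'')/c_1(L)A(S'')$. As $c_1(L)$ is nilpotent, $A(S')=0$
implies $A(S'')=0$. Hence $A(P/B)=0$. The map $P/B\to S$ is a tower of
projective bundles, so $A(P/B)\to A(S)$ is surjective.
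\end{proof}

\subsection{The Hilbert scheme and the vanishing theorem}

Let $\cH_d$ be the moduli space of the following data:
\begin{enumerate}
\item two vector spaces $E_0,E_1$ of dimension $d$,
\item isomorphisms $x_1,\dots,x_k:E_0\to E_1$ and
$y_{k+1},\dots,y_m:E_1\to E_0$,
\item a vector $v\in E_0$ contained in no proper subrepresentation.
\end{enumerate}
Identifying $E_0$ and $E_1$ by $x_1$, we get one space $E$ with a cyclic vector
and $r$ automorphisms
$$
(g_1,\dots,g_r)=(x_2,\dots,x_k,y_{k+1},\dots,y_m).
$$
So $\cH_d$ is an open subset of the noncommutative Hilbert scheme \cite{Re}. It
is a fine moduli space, smooth and quasi-projective of dimension $(r-1)d^2+d$.
With the notation (\ref{linear}), we map $\cH_d$ to $T\times\A^1$ by
$\delta=(\det g_1,\dots,\det g_r)$ and
\begin{equation}
\label{potential}
w=\sum_{j>k}\tr(y_jx_j)=-\sum_{i\leq k}\tr(y_ix_i).
\end{equation}
Note that $\cH_1=T$.

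\begin{proposition}
\label{vanishing}
If $2d>\dim\cA$, then $A(\cH_d)=0$.
\end{proposition}
\begin{proof}
For a point of $\cH_d$, let $F_p\subset E_{p\bmod 2}$ be the span of the images
of $v$ under the paths of length $p,p-2,p-4,\dots$. We put $F_p=0$ for $p<0$.
These subspaces filter $E_0$ and $E_1$ exhaustively, and the arrows map $F_p$
into $F_{p+1}$. Therefore
$$
\gr E=\bigoplus_pF_p/F_{p-2}
$$
is a graded representation of the quiver. It has dimension $2d$ and is
generated by $v$.

We partition $\cH_d$ according to the numbers $\dim F_p$, which are lower
semicontinuous. Let $S$ be a stratum with its reduced structure, and let
$P\to S$ be the bundle of pairs of bases adapted to the two filtrations. By
Lemma \ref{basic} (1) and (3), it is enough to prove $A(P)=0$. The variety $P$
has the following description. The spaces $E_0=E_1=\C^d$ and the coordinate
subspaces $F_p$ are fixed. A point of $P$ consists of a vector $v$ spanning
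$F_0$ and invertible matrices $x_i$ $(i\leq k)$, $y_j$ $(j>k)$, which map each
$F_p$ into $F_{p+1}$ and for which $\gr E$ is generated by $v$.

Choose $j\in\{1,\dots,m\}$, an integer $p$, a basis vector $u\in F_p$, and a
coordinate function $\varphi$ on $E_{p\bmod 2}$ vanishing on $F_p$. We define a
function on $P$ by
$$
f=\varphi(y_jx_ju)\quad(p\text{ even}),\qquad
f=\varphi(x_jy_ju)\quad(p\text{ odd}).
$$
Let $f_1,\dots,f_c$ be all the functions obtained in this way. They depend only
on the representation $\gr E$. At a common zero of them, $y_jx_j$ and $x_jy_j$
act as zero on $\gr E$ for all $j$. Then $\gr E$ would be a cyclic $\cA$-module
of dimension $2d>\dim\cA$. Hence there is no common zero.

We attach an action of $\G_a$ on $P$ to each function $f$. Put
$\nu(z)=\varphi(z)u$. Then $\nu^2=0$, and $\nu F_q\subset F_{q-2}$ for all
$q\equiv p\pmod 2$. An element $s\in\G_a$ changes one arrow by the following
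rule, and fixes $v$ and the other $m-1$ arrows.
$$
\begin{array}{c|cc}
 & j\leq k & j>k\\ \hline
p\text{ even} & x_j\mapsto x_j(1-s\nu) & y_j\mapsto(1+s\nu)y_j\\
p\text{ odd} & x_j\mapsto(1-s\nu)x_j & y_j\mapsto y_j(1+s\nu)
\end{array}
$$
The difference of the new and the old arrow maps $F_q$ into $F_{q-1}$. So the
action does not change $\gr E$. It therefore preserves $P$ and all of
$f_1,\dots,f_c$. It preserves $\delta$, because $1\pm s\nu$ is unipotent. Using
the second expression in (\ref{potential}) for $j\leq k$ and the first for
$j>k$, we find in all four cases
$$
w(s\cdot z)=w(z)+sf(z)\qquad(z\in P).
$$

Now $P$ is the disjoint union of the sets
$P_i=\{f_1=\dots=f_{i-1}=0,\ f_i\neq 0\}$. The action attached to $f_i$ gives an
isomorphism
$$
(P_i\cap\{w=0\})\times\A^1\overset{\simeq}\longrightarrow P_i,\qquad
(z,s)\mapsto\frac{s}{f_i(z)}\cdot z ,
$$
under which $w=s$ and $\delta$ is independent of $s$. By Lemma \ref{basic} (2)
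and (1), we have $A(P_i)=0$ and $A(P)=0$.
\end{proof}

\section{Algebraic correspondence}
\label{correspondence}

\subsection{Flags of submodules}

Let $\cF_d$ be the moduli space of points $(E,g_1,\dots,g_r,v)$ of $\cH_d$
together with a complete flag $0=E^0\subset E^1\subset\dots\subset E^d=E$ of
invariant subspaces. The eigenvalues of $g_1,\dots,g_r$ on $E^s/E^{s-1}$ define
a point $z_s\in T$. We obtain a diagram
$$
T^d\overset{q}\longleftarrow\cF_d\overset{p}\longrightarrow\cH_d ,
$$
in which $p$ is projective. We map $T^d$ to $T\times\A^1$ by
$\delta=z_1\cdots z_d$ and $w=\sum_sw(z_s)$. The determinant and the trace of a
triangular matrix depend only on its diagonal, so this is a diagram over
$T\times\A^1$. The symmetric group $\fS_d$ acts on $T^d$ over $T\times\A^1$, and
hence on $A(T^d)$.

\begin{lemma}
\label{tower}
The map $q$ is smooth and projective of relative dimension $(r-1)d(d-1)/2$.
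\end{lemma}
\begin{proof}
Passing to $E'=E/E^1$ and remembering $z_1=(z_{11},\dots,z_{1r})$ gives a map
$\cF_d\to T\times\cF_{d-1}$. After choosing a splitting, we can write
$$
g_i=\begin{pmatrix}z_{1i}&b_i\\0&g_i'\end{pmatrix},\qquad
v=\begin{pmatrix}c\\v'\end{pmatrix},\qquad (b,c)\in(E'^*)^r\oplus\C .
$$
A change of splitting adds to $(b,c)$ an element in the image of
$$
E'^*\to(E'^*)^r\oplus\C,\qquad
\varphi\mapsto((\varphi g_i'-z_{1i}\varphi)_i,\varphi(v')).
$$
This map is injective since $v'$ is cyclic. The vector $v$ fails to be cyclic
exactly when it generates a complement to $E^1$, that is, when $(b,c)$ lies in
the image. Thus $\cF_d$ is the bundle of lines in the cokernel, which is a
vector bundle of rank $(r-1)(d-1)+1$ over $T\times\cF_{d-1}$. The lemma follows
by induction.
\end{proof}

All three varieties in the diagram are smooth, and $p,q$ are proper. So we have
homomorphisms
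$$
A(T^d)\overset{p_*q^*}\longrightarrow A(\cH_d)
\overset{q_*p^*}\longrightarrow A(T^d).
$$
Let $\varepsilon$ be the character $\sgn^{r-1}$ of $\fS_d$.

\begin{proposition}
\label{symmetrizer}
The composite of these maps is
$\pm\sum_{\sigma\in\fS_d}\varepsilon(\sigma)\sigma$.
\end{proposition}
\begin{proof}
By the composition rule for correspondences which are proper over both factors
(\cite[\S 16.1]{Fu}), the composite is induced by the image under $(q,q)$ of the
refined intersection class on $\cF_d\times_{\cH_d}\cF_d$. By Lemma \ref{tower},
this class has dimension
$$
2\dim\cF_d-\dim\cH_d=rd=\dim T^d .
$$
By the Jordan-H\"older theorem, the image of the fiber product lies in the union
of the graphs $\Gamma_\sigma$ of the permutations of $T^d$. This union has pure
dimension $rd$. So the image of the class is $\sum_\sigma
c_\sigma[\Gamma_\sigma]$ for some integers $c_\sigma$. The construction commutes
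with the \'etale base change $S\mapsto\widetilde S$. It remains to compute
$c_\sigma$, which we do over the open set where $g_1$ has distinct eigenvalues.

Ordering these eigenvalues gives an \'etale $\fS_d$-covering $\cH'$ of the
corresponding open set of $\cH_d$. Explicitly, $\cH'$ is the quotient by the
diagonal torus of the space of $(g_1,\dots,g_r,v)$, where $g_1$ is diagonal with
distinct entries and $v$ is cyclic. Let $L_1,\dots,L_d$ be the eigenline bundles
of $g_1$, and put $\lambda_s=c_1(L_s)$. The $(s,t)$-entry of $g_i$ is a section
of $L_s\otimes L_t^{-1}$.

An invariant flag is a coordinate flag. Hence the pull back of $\cF_d$ to $\cH'$
is the disjoint union of the closed subvarieties $\cF_\sigma$ on which
$g_2,\dots,g_r$ are upper triangular for the ordering $\sigma$. The subvariety
$\cF_{\rm id}$ maps isomorphically onto the corresponding open set of $\cF_d$.
Up to replacing $\sigma$ by $\sigma^{-1}$, the part of the fiber product over
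$\Gamma_\sigma$ is $\cF_{\rm id}\cap\cF_\sigma$. So $c_\sigma$ is the degree of
the class $[\cF_\sigma]$ on a fiber $q^{-1}(z)\subset\cF_{\rm id}$.

The subvariety $\cF_\sigma$ is cut out transversally by one of the two entries
$(s,t)$, $(t,s)$ of each of $g_2,\dots,g_r$, for every pair $s<t$. Therefore
$$
[\cF_\sigma]=\pm\sgn(\sigma)^{r-1}\prod_{s<t}(\lambda_s-\lambda_t)^{r-1},
$$
with a sign independent of $\sigma$. On $q^{-1}(z)$, the entries of
$g_2,\dots,g_r$ above the diagonal form a transversal section of
$\bigoplus_{s<t}(L_s\otimes L_t^{-1})^{\oplus(r-1)}$. At a zero of this section,
all $g_i$ are diagonal, so all coordinates of $v$ are nonzero. There is exactly
one such point modulo the diagonal torus. Hence
$\prod_{s<t}(\lambda_s-\lambda_t)^{r-1}$ has degree one, and
$c_\sigma=\pm\varepsilon(\sigma)$.
\end{proof}

\subsection{Comparison with the powers of $X$}

Let $\Phi\subset\P^{ld+1}$ be the Fermat hypersurface
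$$
\sum_{j>k}\sum_{s=1}^dt_{js}^N+t_0^N=t_\infty^N .
$$
Let $\psi'$ be the character of its group of diagonal automorphisms whose
components are $\chi_j^{-1}$ at $t_{js}$, $\chi_0$ at $t_0$, and
$(\chi_{k+1}\cdots\chi_m)^d\chi_0^{-1}$ at $t_\infty$. It is full by
(\ref{chi0}). We put
$$
M=h(X)_\chi,\qquad J=h(\Phi)_{\psi'} .
$$
By Lemma \ref{rank}, applied to $ld+2$ hyperplanes in $\P^{ld}$, the cohomology
of $J$ is one dimensional. The group $\fS_d$ acts on $\Phi$ through the index
$s$ and fixes $\psi'$. So it acts on $J$, and diagonally on
$M^{\otimes d}\otimes J$.

\begin{proposition}
\label{comparison}
There is an $\fS_d$-equivariant surjection
$A(T^d)\to\CH_*(M^{\otimes d}\otimes J)$.
\end{proposition}
\begin{proof}
Let $\Phi^\circ\subset\Phi$ be the open set where no coordinate vanishes. We
normalize the coordinates on $X^\circ$ and $\Phi^\circ$ by $\eta_1=1$ and
$t_\infty=1$. To a point $((\eta_{js})_{j,s},t)$ of
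$(X^\circ)^d\times\Phi^\circ$, we attach the points $z_s\in T$ with coordinates
$$
x_{is}=\eta_{is}^N\quad(2\leq i\leq k),\qquad
y_{js}=(t_{js}/\eta_{js})^N\quad(j>k),
$$
and the point $\tau\in T$ with coordinates $\prod_s\eta_{is}$ and
$\prod_s(t_{js}/\eta_{js})$. Put $x_{1s}=1$. Then
$\ell_j(x_{1s},\dots,x_{ks})=\eta_{js}^N$, so that
$w(z_s)=\sum_{j>k}t_{js}^N$. Hence $(z,\tau,t_0)$ is a point of
$\widetilde{T^d}$, and we obtain an $\fS_d$-equivariant morphism
$$
\rho:(X^\circ)^d\times\Phi^\circ\to\widetilde{T^d}.
$$
Its image is the open set $V$ where all $\ell_j(x_{1s},\dots,x_{ks})$ are
nonzero.

The source of $\rho$ and $V$ are torsors over the same open subset of $T^d$,
under the groups $G^d\times\mu_N^{ld+1}$ and $\mu_N^r\times\mu_N$. The map
$\rho$ is equivariant for a surjection between these groups. By the formula for
$\tau$, the character $\psi$ pulls back to $\theta=(\chi,\dots,\chi,\psi')$.
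Thus we have
$$
A(T^d)\twoheadrightarrow\CH_*(V)_\psi\simeq
\CH_*((X^\circ)^d\times\Phi^\circ)_\theta .
$$
Each coordinate divisor of $X^d\times\Phi$ is fixed pointwise by a subgroup
$\mu_N$ on which $\theta$ is nontrivial. So its Chow groups have no
$\theta$-part. By the localization sequence, the last group above equals
$\CH_*(X^d\times\Phi)_\theta=\CH_*(M^{\otimes d}\otimes J)$.
\end{proof}

\section{Finite dimensionality}
\label{finite}

\begin{theorem}
\label{criterion}
If $\dim\cA<\infty$, then $h(X_N)_\chi$ has parity $n$ for every $N\geq 3$ and
every full character $\chi$.
\end{theorem}
\begin{proof}
Take $d$ with $2d>\dim\cA$. By Propositions \ref{vanishing} and
\ref{symmetrizer}, the $\varepsilon$-part of $A(T^d)$ is zero. By Proposition
\ref{comparison} and (F2), the $\varepsilon$-part of the motive
$M^{\otimes d}\otimes J$ is zero.

Let $\varepsilon'$ be the character by which $\fS_d$ acts on the one dimensional
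cohomology of $J$, and let $J'$ be the $\varepsilon'$-part of $J$. Let $M'$ be
the $\varepsilon\varepsilon'$-part of $M^{\otimes d}$. Then $M'\otimes J'$ is a
summand of the $\varepsilon$-part of $M^{\otimes d}\otimes J$, so it is zero.
The composite $\mathbf 1\to J'\otimes J'^\vee\to\mathbf 1$ is the Euler
characteristic of $J'$, which is $\pm1$. Hence $M'$ is a summand of
$M'\otimes J'\otimes J'^\vee=0$.

Now $M'$ is either $\Sym^dM$ or $\bigwedge^dM$, so $M$ is odd or even. By Lemma
\ref{rank}, it has nonzero cohomology in degree $n$. Therefore it has parity $n$
by (F1).
\end{proof}

The following proposition is proved in the next section.

\begin{proposition}
\label{existence}
If $(k-2)(l-2)\leq 3$, then $\dim\cA<\infty$ for all arrangements in a nonempty
Zariski open set.
\end{proposition}

\begin{theorem}
\label{main}
If $(n-1)(m-n-3)\leq 3$, then for every $N$ and every arrangement in general
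position, we have $h(X_N)=h(\P^n)\oplus P(X_N)$ with $P(X_N)$ of parity $n$. In
particular, $h(X_N)$ is finite dimensional.
\end{theorem}
\begin{proof}
As $P(X_N)$ is a summand of $P(X_{3N})$, we may assume $N\geq 3$. The inequality
is inherited by subarrangements. By Lemma \ref{reduction}, it suffices to treat
$h(X_N)_\chi$ for a full character $\chi$.

The varieties $X_N$ form a smooth projective family over the irreducible variety
$B$ of arrangements in general position. For each $d$, the projector defining
$\bigwedge^dh(X_N)_\chi$ or $\Sym^dh(X_N)_\chi$ is the restriction of a cycle on
the $2d$-th fiber power of this family. The locus where such a restriction is
zero in the Chow group is a countable union of closed subsets of $B$
(\cite[\S 3.1]{Vo}). So the locus where $h(X_N)_\chi$ has parity $n$ is also a
countable union of closed subsets. By Theorem \ref{criterion} and Proposition
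\ref{existence}, it contains a nonempty open set. Hence one of these closed
subsets is $B$.
\end{proof}

\begin{theorem}
\label{double plane}
Let $D$ be the minimal resolution of the double covering of $\P^2$ branched
along eight lines in general position. Then $h(D)$ is finite dimensional. For
very general lines, it is not of abelian type.
\end{theorem}
\begin{proof}
A blowing up of $X_2$ at points surjects onto $D$. So $h(D)$ is a summand of the
sum of $h(X_2)$ and Lefschetz motives, and Theorem \ref{main} applies.

Let $H$ be the anti-invariant part of the second rational cohomology of the
singular double covering. It is a summand of $H^2(D,\Q)$ with Hodge numbers
$(3,9,3)$. By \cite{Xu}, the Zariski closure of the monodromy group on $H$
contains $SO(H)$. Hence so does the Mumford-Tate group of a very general member
(\cite[Proposition 7.5]{De}). Its Lie algebra then contains $(\bigwedge^2H)(2)$,
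whose component of type $(2,-2)$ is $\bigwedge^2H^{2,0}\neq 0$.

If $h(D)$ were of abelian type, this Lie algebra would be a subquotient of the
endomorphisms of the first cohomology of an abelian variety. It would have only
the types $(1,-1)$, $(0,0)$ and $(-1,1)$, which is a contradiction.
\end{proof}

\begin{corollary}
\label{threefolds}
Let $Z$ be a smooth projective threefold rationally dominated by an abelian
covering of $\P^3$ branched along at most seven planes in general position. Then
$h(Z)$ is finite dimensional, and every numerically trivial cycle on $Z$ is
smash nilpotent.
\end{corollary}
\begin{proof}
There is a surjection $f:X'\to Z$, where $X'$ is obtained from some $X_N$ by
blowing up points and smooth curves. By Theorem \ref{main} and (F1), $h(X')$ is
the sum of powers of the Lefschetz motive and an odd motive. It contains $h(Z)$
as a summand. If $z$ is numerically trivial, then $f^*z$ has no component in the
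Lefschetz motives. So it is smash nilpotent by (F1), and so is
$z=f_*f^*z/\deg f$.
\end{proof}

The corollary applies to all smooth projective models of (\ref{CY}). The
normalization of (\ref{CY}) has quotient singularities. Its dualizing sheaf is
generated by $\ell_1\cdots\ell_5\,\Omega/\eta^3$, where $\Omega$ is the standard
$3$-form of $\P^3$.

\section{Arrangements satisfying the condition in Theorem \ref{criterion}}
\label{del pezzo}

We prove Proposition \ref{existence}. The formulas (\ref{linear}) are symmetric
in $x$ and $y$. Exchanging the two vertices and replacing $(a_{ij})$ by
$-{}^t(a_{ij})$ gives the algebra of the associated arrangement, with $k$ and
$l$ exchanged. So we may assume $k\leq l$. Then either $k\leq 2$, or $k=3$ and
$m\leq 8$.

Suppose $k\leq 2$. If $a\neq c$, every $x_b$ is a linear combination of $x_a$
and $x_c$, so $y_ax_by_c=0$. By (\ref{gale}), $y_a$ is a linear combination of
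the $y_c$ with $c\neq a$. Hence $y_ax_by_a=0$ as well. Thus every path
containing two arrows $y$ is zero in $\cA$, and $\dim\cA<\infty$.

Suppose $k=3$. For $m<8$, the algebra $\cA(\ell_1,\dots,\ell_m)$ is the quotient
of $\cA(\ell_1,\dots,\ell_8)$ by $y_{m+1},\dots,y_8$. So we may assume $m=8$.
Let $W$ be the three dimensional space of linear forms, and let $\P(W)$ be the
plane of lines in $W$. Let $\pi:Y\to\P(W)$ be the blowing up at the eight points
$[\ell_j]$, with exceptional curves $e_j$. For arrangements in a nonempty open
set, $Y$ is a del Pezzo surface of degree one. We prove $\dim\cA<\infty$ under
this assumption.

Let $\Lambda$ be the algebra of the quiver
$$
0\overset{\alpha_j}\longrightarrow o_j\overset{\beta_j}\longrightarrow 1
\qquad(j=1,\dots,8)
$$
with the relations $\sum_jc_j\beta_j\alpha_j=0$ for all $(c_j)$ such that
$\sum_jc_j\ell_j=0$. It has global dimension two, because the quiver has no path
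of length three.

\begin{lemma}
\label{serre}
The sixth power of the Serre functor of $D^b(\Lambda)$ is the shift $[10]$.
\end{lemma}
\begin{proof}
Consider the following vector bundles on $Y$:
$$
\pi^*\cO(-1),\quad \pi^*\Omega^1(1),\quad
\cO(-e_1),\ \dots,\ \cO(-e_8),\quad \cO .
$$
We have $R\pi_*\cO(e_j)=\cO$. Moreover, $R\pi_*\cO(-e_j)$ and
$R\pi_*\cO(e_i-e_j)$ $(i\neq j)$ are the ideal sheaf of the point $[\ell_j]$.
Together with Beilinson's collection $\cO(-1),\Omega^1(1),\cO$ on the plane,
this shows that the sequence is exceptional and that the $\cO(-e_j)$ are
mutually orthogonal. It generates $\pi^*D^b(\P(W))$ and the sheaves $\cO_{e_j}$.
So it is full by the blowing up formula \cite{Or}.

By the Euler sequence, $R\Hom(\Omega^1(1),\cO)=W$. Restriction to the point
$[\ell_j]$ is the surjection $W\to W/\C\ell_j$. Therefore
$$
R\Hom(\pi^*\Omega^1(1),\cO(-e_j))=\C\ell_j,\qquad R\Hom(\cO(-e_j),\cO)=\C .
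$$
Thus the last ten bundles form a strong exceptional collection with endomorphism
algebra $\Lambda$. By \cite{Bo}, $D^b(\Lambda)$ is equivalent to the left
orthogonal of $\pi^*\cO(-1)$. After a mutation and a twist, it is equivalent to
$\cO^\perp\subset D^b(Y)$.

We now use the following theorem of Kuznetsov \cite[\S 4]{Ku}. Let $Y$ be a
smooth hypersurface of degree $e$ in the stack $\P(w_0,\dots,w_s)$, and suppose
that $e<|w|=\sum_i w_i$ and $\gcd(e,|w|)=1$. Then the $e$-th power of the Serre
functor of $\langle\cO,\dots,\cO(|w|-e-1)\rangle^\perp$ is the shift
$[(s+1)e-2|w|]$. A del Pezzo surface of degree one is a smooth sextic in
$\P(1,1,2,3)$, so the shift is $[24-14]=[10]$.
\end{proof}

\begin{proposition}
In $\cA$, every path containing six arrows $y$ is zero. In particular,
$\dim\cA<\infty$.
\end{proposition}
\begin{proof}
Let $\Lambda^*$ be the dual bimodule of $\Lambda$. We put
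$$
\Theta=R\Hom_\Lambda(\Lambda^*,\Lambda)[2],\qquad
\Xi=H^0(\Theta)=\Ext^2_\Lambda(\Lambda^*,\Lambda).
$$
The complex $\Theta$ has cohomology only in degrees $\leq 0$. The derived tensor
product with $\Theta[-2]$ is the inverse of the Serre functor. By Lemma
\ref{serre}, the sixth derived tensor power of $\Theta$ is isomorphic to
$\Lambda[2]$ as a one-sided module. Its $H^0$ is the sixth tensor power of $\Xi$
over $\Lambda$, which is therefore zero.

By \cite[\S 6.9]{Ke}, the tensor algebra $\Pi$ of $\Xi$ over $\Lambda$ is the
Jacobian algebra of the following quiver with potential. One adds a reversed
arrow for each member of a basis of the minimal relations of $\Lambda$. The
potential is the sum of the products of these arrows with the corresponding
relations. The tensor degree is the number of new arrows.

In our case, the new arrows go from $1$ to $0$ and span the dual of the space of
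relations $(c_j)$. This dual is spanned by the coordinate functions $y_j$,
subject to (\ref{gale}). The potential is $\sum_jy_j\beta_j\alpha_j$. Hence $\Pi$
is defined by the relations of $\Lambda$ together with
$$
\alpha_jy_j=0,\qquad y_j\beta_j=0\qquad(j=1,\dots,8),
$$
and every path containing six arrows $y$ is zero in $\Pi$.

Let $(E_0,E_1)$ be any $\cA$-module. At the vertex $o_j$ we place the image of
$x_j$. We let $\alpha_j$ be the map induced by $x_j$, and $\beta_j$ the
inclusion into $E_1$. The relations $x_jy_j=0$ and $y_jx_j=0$ give
$\alpha_jy_j=0$ and $y_j\beta_j=0$. So we obtain a $\Pi$-module with
$x_j=\beta_j\alpha_j$. Applying this to the module $\cA$ itself, we get the
assertion.
\end{proof}

This completes the proof of Proposition \ref{existence}, and hence of Theorems
\ref{intro1} and \ref{intro2}. Finally, we show why Theorem \ref{criterion} does
not apply to the double coverings of \cite{T2}.

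\begin{proposition}
\label{octad}
If $(n,m)=(3,8)$ and the points $[\ell_j]$ form a regular Cayley octad, then
$\dim\cA=\infty$.
\end{proposition}
\begin{proof}
The eight points lie on a net of quadrics. So there is a nontrivial relation
$\sum_jc_j\,\ell_j\otimes\ell_j=0$. Let $Q$ be a nonsingular member of the net,
regarded as a quadratic form on the space spanned by the $\ell_j$. Let $E_0,E_1$
be the even and odd parts of its Clifford algebra. We let $x_j$ act by $\ell_j$
and $y_j$ by $c_j\ell_j$. Then (\ref{gale}) holds, and $\ell_j^2=Q(\ell_j)=0$.
So $(E_0,E_1)$ is an $\cA$-module.

Choose $j$ with $c_j\neq 0$, and $i$ such that $b=\ell_i\ell_j+\ell_j\ell_i$ is a
nonzero scalar. Then $(\ell_j\ell_i)^2=b\,\ell_j\ell_i\neq 0$. Hence $y_jx_i$ is
not nilpotent in the graded algebra $\cA$.
\end{proof}

\end{document}
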